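\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\sP}{\mathsf P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
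\DeclareMathOperator{\sgn}{sgn}

\title[The KPZ fixed point for speed-change exclusion]{Convergence to the KPZ fixed point for speed-change exclusion processes at fixed asymmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the strong KPZ universality conjecture, in equilibrium, for one-dimensional exclusion processes with Bernoulli invariant measures. The rates are fixed and of finite range. They may depend on the neighbouring configuration and on non-conserved internal states. We assume neither attractiveness nor integrability, and the flux need not be concave. At every density where the flux has non-zero curvature, the rescaled height function converges to the KPZ fixed point. In particular, the current along a characteristic has Baik--Rains fluctuations. The proof adds a large reversible dynamics, traps the resulting process between TASEP and the KPZ equation, and removes the added dynamics by analytic continuation. The comparison with TASEP rests on local operators that commute with its generator and realize any prescribed polynomial flux.
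\end{abstract}

\maketitle

\section{Introduction}

At large scales, a driven one-dimensional system with a conserved quantity is expected to forget almost all of its microscopic rules. Suppose that the stationary flux $j$ has non-zero curvature at the density $\rho$. The integrated current should then have fluctuations of order $t^{1/3}$, correlated over distances of order $t^{2/3}$. After rescaling they should be described by a single Markov process, the \emph{KPZ fixed point} \cite{MQR}, and only $j''(\rho)$ and the compressibility should survive in the limit. This is the \emph{strong KPZ universality conjecture}. It is also the basic ingredient of nonlinear fluctuating hydrodynamics \cite{Spo}, which assigns this behaviour to the self-coupled modes of systems with several conservation laws.

For non-integrable dynamics, the rigorous theory is mostly about \emph{weak} universality. There the asymmetry vanishes at a tuned rate and the limit is the stochastic Burgers equation \cite{BG,GJ,GP}. Da Cunha and Sasada \cite{DS} recently proved such a theorem for their exclusion process with energy (EPE), with an asymmetry of order $N^{-1/2}$. The predictions that motivate their work concern dynamics whose rates do not change with the scale.

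In this paper we prove the prediction at fixed rates for all irreducible finite-range exclusion processes that preserve the Bernoulli measures and have no other conservation law. The sites may carry internal states. The class contains non-attractive models, and every polynomial vanishing at $0$ and $1$ occurs as a flux. It also contains two one-component versions of the EPE at fixed asymmetry: the EPE in contact with a heat bath, and the EPE at full particle density.

At fixed asymmetry, limit laws were first obtained for solvable models. For the totally asymmetric simple exclusion process (TASEP), see \cite{FS} in equilibrium and \cite{MQR} for general initial data. For the nearest-neighbour asymmetric process, see \cite{Agg,QS,ACH}. Beyond solvability, the order of the fluctuations was found for some attractive systems by coupling \cite{BS,BKS}, and for exclusion processes with constant finite-range rates by comparing resolvents \cite{QV}. The closest earlier work is that of Quastel and Sarkar \cite{QS}, who compare transition probabilities with those of TASEP through Dirichlet forms. The exclusion processes in \cite{QV,QS} have constant jump rates, so they are attractive and their flux is the same parabola as for TASEP. We know of no earlier theorem identifying the limit law for a general class of non-attractive processes.

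The proof has three steps. First, we add to the generator $\cL$ a large multiple $\nu\cT$ of a reversible local generator. This does not change the flux, and it makes the dynamics preserve an order on height functions. For such dynamics, correlations of monotone observables depend monotonically on the viscosity. Adding much more viscosity gives a one-sided bound in terms of the KPZ equation.

Second, we need the opposite bound in terms of TASEP, whose flux differs from $j$. We construct a local operator $\cH$ with flux exactly $j$ that commutes with the TASEP generator. It is not a Markov generator, but it never has to be exponentiated. The difference $\cL-\cH$ has zero flux and is dominated by $\nu\cT$. Commutation then moves the remaining mismatch onto a smooth observable, where it is negligible. Both bounds converge to the KPZ fixed point.

Third, the characteristic functions of the process generated by $\cL+z\cT$ are bounded and analytic in $z$ on a half-plane containing $0$. Convergence for large real $z$ therefore implies convergence at $z=0$.

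Several of the tools are known. Operators commuting with TASEP come from its integrable structure and were described by Golinelli and Mallick \cite{GM}; we give a direct construction and compute the fluxes. Interpolation between monotone semigroups is classical \cite{HP}. The decomposition of operators with zero flux follows the idea behind the sector condition of \cite{Var}. The coupling in Lemma~\ref{lem:window} is the one used in \cite{Lac}, and the averaging in Lemma~\ref{lem:BG} is that of \cite{GJS}.

We do not treat deterministic initial data or non-Bernoulli invariant measures. We also do not treat two conservation laws. The normal modes of the full EPE at fixed asymmetry remain open, because the last step requires $\cL$ to relax everything that $\cT$ relaxes.

\subsection*{Outline of the paper}
Section~\ref{sec:model} defines the model and states the results. Section~\ref{sec:comm} constructs $\cH$, and Section~\ref{sec:mono} constructs $\cT$. The two bounds are proved in Sections~\ref{sec:tasep} and~\ref{sec:weak}. Section~\ref{sec:ident} identifies the limit for large $\nu$, and Section~\ref{sec:cont} removes $\nu\cT$.

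\subsection*{General notation}
\begin{itemize}
\item $\tau_x$ is the translation by $x$, and $\chi=\rho(1-\rho)$.
\item $C(\R)$ carries the topology of locally uniform convergence.
\item Constants $c,C>0$ may change from line to line. They do not depend on the scaling parameter $N$, unless written $C_N$.
\item We omit integer parts. This is harmless, since a shift by one site changes a rescaled height by at most $N^{-1/2}$.
\end{itemize}

\section{Exclusion processes with speed change}\label{sec:model}

\subsection{The model}
Let $\Sigma$ be a finite set of \emph{marks}, possibly a singleton, and let $\pi$ be a probability on $\Sigma$ with full support. A configuration is $\eta=(\xi_x,\sigma_x)_{x\in\Z}$, where $\xi_x\in\{0,1\}$ is the occupation variable and $\sigma_x\in\Sigma$. We put $\mu_\rho=(\mathrm{Ber}(\rho)\otimes\pi)^{\otimes\Z}$.

Fix a period $k\ge1$ and a range $R\geq 2k$. Consider real coefficients $c(\zeta,\zeta')$, indexed by distinct patterns on $R$ sites, which vanish unless $\zeta$ and $\zeta'$ contain the same number of particles. They define a \emph{local operator}
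\[
\cM=\sum_{x\in k\Z}\cM_x,\qquad
\cM_xf(\eta)=\sum_{\zeta'}c\big(\eta|_{\{x+1,\dots,x+R\}},\zeta'\big)\,\big[f(\eta^{x,\zeta'})-f(\eta)\big],
\]
where $\eta^{x,\zeta'}$ is $\eta$ with $\zeta'$ written in the window $\{x+1,\dots,x+R\}$. We call $\cM$ a \emph{generator} if all coefficients are non-negative. Translation invariant operators are viewed as $k$-periodic by grouping terms.

We call $\cM$ \emph{invariant} if $\mu_\rho(\cM f)=0$ for all local $f$. The adjoint $\cM_0^*$ in $L^2(\mu_\rho)$ does not depend on $\rho\in(0,1)$. Expand $\cM_0^*1$ in a product orthonormal basis. Invariance says that its coefficients sum to zero along each orbit of $k\Z$. Equivalently,
\begin{equation}\label{eq:grad}
\cM_0^*1=g-\tau_kg\quad\text{for a function $g$ of the sites }1,\dots,R-k .
\end{equation}
So invariance does not depend on $\rho$, and it also holds on large rings. In that case $\cM^*$ is the local operator with reversed moves.

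We consider a generator $\cL$ satisfying two assumptions.
\begin{itemize}
\item[(A1)] $\cL$ is invariant.
\item[(A2)] If two configurations agree outside a finite set and have the same number of particles in it, then they are connected by finitely many moves of positive rate, each performed forwards or backwards.
\end{itemize}

\subsection{Height function and flux}
Fix $\rho\in(0,1)$. The \emph{height function} has increments $h(x)-h(x-1)=\rho-\xi_x$ and is interpolated linearly. It increases by one at $x$ when a particle crosses from $x$ to $x+1$. Local operators act on functions of $(h,\sigma)$, a move leaving the heights outside its window unchanged.

The \emph{flux} of an invariant operator $\cM$ is $j(\rho)=\mu_\rho(\cM h(0))$. It is a polynomial vanishing at $0$ and $1$. The mean current is the same across all bonds, and a move changes $\sum_yh(y)$ by the change in $\sum_yy\xi_y$. Hence, by \eqref{eq:grad},
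\begin{equation}\label{eq:flux}
j(\rho)=\frac1k\,\mu_\rho\Big(\cM_0\sum_{y=1}^Ry\xi_y\Big)=-\rho(1-\rho)\,\frac{d}{d\rho}\mu_\rho(g).
\end{equation}
For the process with $h_0(0)=0$, the rescaled height is
\[
\fh^N_t(x)=N^{-1/2}\big[h_T\big(Nx+j'(\rho)T\big)-j(\rho)T\big],\qquad T=N^{3/2}t .
\]

Let $\fh$ be the KPZ fixed point of \cite{MQR}. It is normalized so that Brownian motion with variance $2$ is invariant modulo vertical shifts. For $\lambda\ne0$, the \emph{fixed point with parameters $(\chi,\lambda)$} is
\[
\fk_t(x)=\sgn(\lambda)\sqrt{\chi/2}\;\fh\big(|\lambda|\sqrt{2\chi}\,t,\,x\big).
\]

\subsection{Main results}

\begin{theorem}[Strong KPZ universality]\label{thm:main}
Let $\cL$ satisfy {\rm(A1)} and {\rm(A2)}, and let $\rho\in(0,1)$ be such that $j''(\rho)\ne0$. Start the process from $\mu_\rho$, or more generally from laws $\mu^N$ such that $\sup_NH(\mu^N|\mu_\rho)<\infty$ and $\fh^N_0$ converges in law to some $\fk_0$. Then, for all $0\le t_1<\dots<t_n$,
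\[
(\fh^N_{t_1},\dots,\fh^N_{t_n})\Longrightarrow(\fk_{t_1},\dots,\fk_{t_n})\quad\text{in }C(\R)^n,
\]
where $\fk$ is the fixed point with parameters $(\chi,j''(\rho))$ started from $\fk_0$.
\end{theorem}

Here $H$ is the relative entropy. With Brownian initial data, $\fh(1,0)$ has the Baik--Rains law $F_0$ \cite{BR,FS}. This gives the following.

\begin{corollary}[Current fluctuations]
Under $\mu_\rho$, as $t\to\infty$,
\[
\sgn(j''(\rho))\;\frac{h_t(j'(\rho)t)-j(\rho)t}{\big(\frac12|j''(\rho)|\chi^2\,t\big)^{1/3}}\Longrightarrow F_0 .
\]
\end{corollary}

The theorem applies to the following examples.
\begin{itemize}
\item \emph{The Katz--Lebowitz--Spohn model with Bernoulli measures} \cite{KLS}. A particle jumps from $x$ to an empty site $x+1$ at rate $1+\delta(1-\xi_{x-1}-\xi_{x+2})$, with $|\delta|<1$. The flux is $\rho(1-\rho)(1+\delta(1-2\rho))$. The process is not attractive for $\delta\ne0$, and the flux is not concave for $|\delta|>1/3$.
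\item \emph{The EPE in a heat bath.} Take the rates of \cite{DS} with a fixed asymmetry for which they are non-negative. The marks are the energies in $\{1,\dots,\kappa\}$, holes carry fictitious marks, and each mark is resampled at rate one from its binomial law $\pi$. Invariance is proved in \cite{DS}. The flux is $(\kappa-1)(\alpha_p+\alpha_e\bar e)\rho(1-\rho)$, where $\bar e$ is the mean of $\pi$.
\item \emph{The EPE at full density.} The energy then performs an asymmetric partial exclusion process. Splitting each site into $k=\kappa-1$ sites puts it in our class.
\end{itemize}

\subsection{Results taken from the literature}
We use three theorems.

\smallskip
\noindent\textbf{(K1) TASEP} (\cite{MQR} for $\rho=1/2$, \cite{ACH} for all $\rho$). Consider TASEP with rate $\gamma>0$. Take deterministic initial data whose rescaled heights are bounded by $C(1+|x|)$ and converge in $C(\R)$. Then $\fh^N_t$ converges in finite-dimensional distributions to the fixed point with parameters $(\chi,-2\gamma)$ started from the limit.

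\smallskip
\noindent\textbf{(K2) The KPZ equation} \cite{QS,Vir,Wu}. Let $\fk^\eps$ be the Cole--Hopf solution of
\begin{equation}\label{eq:KPZ}
\partial_t\fk^\eps=\eps\,\partial_x^2\fk^\eps+\tfrac\lambda2(\partial_x\fk^\eps)^2+\sqrt{2\eps\chi}\,\dot W ,
\end{equation}
started from a two-sided Brownian motion with variance $\chi$, and centred by its mean. There are constants $c_\eps$ such that $(\fk^\eps_0,\fk^\eps_t-c_\eps t)\Rightarrow(\fk_0,\fk_t)$ as $\eps\to0$, where $\fk$ has parameters $(\chi,\lambda)$. By scaling, this is the long-time limit of the KPZ equation.

\smallskip
\noindent\textbf{(K3) Energy solutions} \cite{GJ,GP}. Let $\mathcal Y$ be a continuous process with values in tempered distributions, such that each $\mathcal Y_t$ is a white noise with variance $\chi$. Put
\[
\mathcal A^\delta_{s,t}(\varphi)=\int_s^t\!\!\int\mathcal Y_r\big(\delta^{-1}\one_{[x,x+\delta]}\big)^2\varphi'(x)\,dx\,dr .
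\]
Assume that $\E|\mathcal A^\delta_{s,t}-\mathcal A^{\delta'}_{s,t}|^2\le C\delta(t-s)\|\varphi'\|_2^2$ for $\delta'<\delta$, and call $\mathcal A$ the limit as $\delta\to0$. Assume that
\[
\mathcal Y_t(\varphi)-\mathcal Y_0(\varphi)-\eps\int_0^t\mathcal Y_s(\varphi'')\,ds+\tfrac\lambda2\mathcal A_{0,t}(\varphi)
\]
is a continuous martingale with quadratic variation $2\eps\chi t\|\varphi'\|_2^2$. Assume the same for the time-reversed process, with $-\lambda$ in place of $\lambda$. Then $\mathcal Y$ has the law of $\partial_x\fk^\eps$.

\subsection{Reductions}
Reflecting space changes the sign of $j$, so we assume from now on that
\[
\gamma:=-j''(\rho)/2>0 .
\]
We work on a ring of $k\lceil N^3\rceil$ sites. All the processes below have rates $O(N^{1/2})$ and run for a time $O(N^{3/2})$, so information travels a distance $O(N^2)$. With probability tending to one, the ring and line processes can therefore be coupled to agree on the region that we observe.

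A \emph{state} is a pair $\omega=(h,\sigma)$, where $\xi$ and $\sigma$ are periodic and $h(0)\in\R$ is arbitrary. On states we use the infinite measure
\[
m=N^{-1/2}\,dh(0)\otimes\mu_\rho,\qquad \langle f,u\rangle=\int fu\,dm .
\]
Every invariant generator preserves $m$, and its adjoint is $\cM^*$.

\section{Operators commuting with TASEP}\label{sec:comm}

Let $h^x$ be $h$ raised by one at the site $x$ of the ring, and put
\[
e_xf=\xi_x(1-\xi_{x+1})\,[f(h^x,\sigma)-f(h,\sigma)],\qquad \cK=\sum_xe_x,\qquad \cS=\cK+\cK^* .
\]
Thus $\cK$ generates TASEP and $\cS$ generates symmetric simple exclusion. Both leave the marks in place.

\begin{proposition}\label{prop:H}
Let $P$ be a polynomial with $P(0)=P(1)=0$. There is an invariant, translation invariant local operator $\cH$, not involving the marks, which has flux $P$ and commutes with $\cK$ on every large ring.
\end{proposition}

\begin{proof}
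We have
\begin{equation}\label{eq:TL}
e_x^2=-e_x,\qquad e_xe_{x\pm1}e_x=0,\qquad e_xe_y=e_ye_x\quad(|x-y|\ge2).
\end{equation}
The first relation holds because $e_xf$ vanishes after the jump across $(x,x+1)$. For the second, note that no jump across a neighbouring bond is possible before that jump. After it, $e_xf$ vanishes, and it still vanishes after a further jump across a neighbouring bond.

\emph{Construction.} Let $w$ be a formal variable, and put $a=w$ and $b=w/(1-w)$, so that $1/a-1/b=1$. A \emph{word} on an integer interval $I$ is a product of the $e_y$, $y\in I$, each appearing once. It is determined by recording, for each pair $y,y+1\in I$, which of $e_y$ and $e_{y+1}$ comes first. Give the pair the weight $a$ if $e_y$ comes first, and $-b$ otherwise. The weight of a word is the product over its pairs. Let $\cH(w)$ be the weighted sum of all words on all intervals. Each coefficient of this power series is a local operator.

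\emph{Commutation.} Let $W$ be a word on $I$ with $|I|\ge2$, and let $y\in I$. Call $y$ a \emph{source} if no neighbour precedes $e_y$ in $W$, and a \emph{sink} if no neighbour follows it. By \eqref{eq:TL}, $e_yW=-W$ if $y$ is a source, and $e_yW=0$ if exactly one neighbour precedes $e_y$. The symmetric statements hold for $We_y$.

If two neighbours precede $e_y$, write $W=W_0e_y$ and put $W'=e_yW_0$. Then $W'$ has the same weight as $W$, and $e_yW=W'e_y$. All such terms therefore cancel in $[\cK,\cH(w)]$.

What remains is a combination of words. We compute the coefficient of $W$, divided by its weight. The terms $[e_y,W]$ with $y\in I$ contribute the number of sinks minus the number of sources. Sources and sinks alternate along $I$, so this amounts to $-\frac12$ for each endpoint that is a source and $+\frac12$ for each endpoint that is a sink. The word $W$ also arises from the two shorter words obtained by deleting an endpoint. The left endpoint contributes in this way $1/a$ if it is a source and $1/b$ if it is a sink. The right endpoint contributes $-1/b$ if it is a source and $-1/a$ if it is a sink. In every case the left endpoint gives $\frac1w-\frac12$ in total, and the right endpoint gives the opposite. Hence $[\cK,\cH(w)]=0$.

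\emph{Invariance.} Let $\cH$ be a coefficient of $\cH(w)$. On a large ring, $\cK^*\cH^*1=\cH^*\cK^*1=0$. So $\cH^*1$ is constant among configurations with a given number of particles. Its mean over these configurations is zero, because $\cH1=0$. Thus $\cH^*1=0$, which gives \eqref{eq:grad}.

\emph{Flux.} The weighted sum $Y_n$ of the words on $\{1,\dots,n\}$ satisfies $Y_1=e_1$ and $Y_{n+1}=aY_ne_{n+1}-be_{n+1}Y_n$. By induction,
\[
\psi_n:=Y_n\xi_{n+1}=a^{n-1}\xi_1(1-\xi_2)\cdots(1-\xi_{n+1}),\qquad
Y_n\sum_yy\xi_y=(1-\xi_{n+1})\,\theta_n ,
\]
where $\theta_1=\xi_1$ and $\theta_{n+1}=a\psi_n-b\,\xi_{n+1}\theta_n$. Here $\theta_n$ depends only on $\xi_1,\dots,\xi_n$. Take expectations and sum over $n$. By \eqref{eq:flux}, the flux of $\cH(w)$ is
\[
\frac{\rho(1-\rho)}{(1-a(1-\rho))(1+b\rho)}=(1-w)\sum_{n\ge0}(n+1)\,w^n\rho(1-\rho)^{n+1}.
\]
The coefficients of $\cH(w)/(1-w)$ thus have fluxes $(n+1)\rho(1-\rho)^{n+1}$. These span the polynomials vanishing at $0$ and $1$.
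\end{proof}

From now on $\cH$ has the same flux $j$ as $\cL$. Let $\bar\cL$ be the generator on occupation variables obtained by averaging the rates of $\cL$ over the marks and over the $k$ translations. It is invariant and has flux $j$. We enlarge $R$ so that $\cL$, $\bar\cL$ and $\cH$ all have range $R$.

\section{Monotonicity estimates}\label{sec:mono}

\subsection{Increasing functions}
A \emph{raise at $z$} is a pair of states $(\omega,\omega')$ such that $h'=h^z$ and the marks agree except possibly at $z$ and $z+1$. A function is \emph{increasing} if $f(\omega')\ge f(\omega)$ for every raise. Define
\begin{align*}
\cI&=\{f\text{ increasing}:\ 0\le f\le1,\ f-\one_{\{h(0)>0\}}\in L^1(m)\},\\
\cI_0&=\{f\in\cI:\ f\text{ does not depend on the marks}\},\qquad \cD=\{1-f:f\in\cI_0\}.
\end{align*}
The product of an element of $\cI$ and an element of $\cD$ is integrable. On the ring all local operators are bounded, so differentiation in time and passage to adjoints are justified for such products. Since $\cK$ preserves $m$,
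\begin{equation}\label{eq:mass}
\sum_z\int e_zf\,dm=\int\cK\one_{\{h(0)>0\}}\,dm=\chi N^{-1/2}\qquad(f\in\cI).
\end{equation}

View a height function as the set of unit cells lying below it, a flip adding or removing one cell. Give each cell a clock for addition and a clock for removal, and use the same clocks for all initial conditions. This coupling preserves inclusion. Hence the semigroups of $\cK$, $\cK^*$ and $\cS$ preserve $\cI_0$.

\subsection{A reversible generator}
Let $\Lambda$ be a window of $2R$ consecutive sites. The \emph{class} of a state consists of all states obtained from it by one particle-conserving move in $\Lambda$. Let $\osc_\Lambda f(\omega)$ be the oscillation of $f$ over the class of $\omega$. The class is \emph{degenerate} if $\Lambda$ is full or empty.

Let $\cS_\Lambda$ generate symmetric exclusion inside $\Lambda$, and let $\Pi_\Lambda$ average over the marks in $\Lambda$. We define
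\[
\cT=\sum_{\Lambda}\big(e^{\cS_\Lambda}\Pi_\Lambda-1\big).
\]
This is a reversible local generator, so it has zero flux. Its rates are positive within each class. In particular $\cH+\nu\cT$ satisfies (A1) and (A2) for large $\nu$, so every polynomial vanishing at $0$ and $1$ is the flux of a model in our class.

\begin{lemma}\label{lem:window}
Let $f$ be bounded and increasing, and put $f_t=e^{t\cS_\Lambda}\Pi_\Lambda f$.
\begin{enumerate}
\item The function $f_t$ is increasing.
\item On non-degenerate classes, $\osc_\Lambda f\le C\osc_\Lambda\Pi_\Lambda f$.
\item If $(\omega,\omega')$ is a raise at $z$ with $z,z+1\in\Lambda$, then $f_t(\omega')-f_t(\omega)\ge c\,\osc_\Lambda f(\omega)$ for all $t\in[\frac12,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Start from a raise at $z$. Use common clocks, and common new marks in $\Lambda$. The final heights are ordered. The final marks can differ only at $z$ or $z+1$, and only if that site is outside $\Lambda$. In that case the two heights at $z$ have not moved. So the final states are connected by a sequence of raises.

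(2) A non-degenerate class has a highest and a lowest height function, and they differ at every interior point. Let $A(\sigma)$ and $B(\sigma)$ be the values of $f$ at these two height functions. Going from the lowest to the highest by raises, we may change every mark in $\Lambda$. Hence $\min A\ge\max B$. Since $\pi$ has full support,
\[
\osc_\Lambda f=\max A-\min B\le C(\Pi_\Lambda A-\Pi_\Lambda B)=C\osc_\Lambda\Pi_\Lambda f .
\]

(3) The cells between the lowest and the highest function form a rectangle, with a unique top cell. Initially the two height functions differ by one cell $d$. Ring the addition clocks of all cells other than $d$, in increasing order. The upper function becomes the highest one. The lower one still misses $d$, and hence misses the top cell. Now ring the removal clocks of all cells other than the top cell, in decreasing order. The upper function does not move, and the lower one becomes the lowest. This sequence of rings, with no others, has probability at least $c$. We conclude by (1) and (2).
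\end{proof}

\begin{proposition}[Attractiveness]\label{prop:attr}
Let $\mathcal G$ be an invariant generator of range $R$. For all large $\nu$, uniformly in $N$, the semigroup of $\mathcal G+\nu\cT$ preserves $\cI$.
\end{proposition}

\begin{proof}
Let $f$ be bounded and increasing, let $(\omega,\omega')$ be a raise at $z$, and write $\nabla f=f(\omega')-f(\omega)$. Put $\Lambda=\{z-R+1,\dots,z+R\}$.

A term $\mathcal G_x$ whose window avoids $z$ and $z+1$ has the same rates in both states, and its moves turn the raise into another raise. So $\nabla\mathcal G_xf\ge-C\nabla f$. The remaining terms act inside $\Lambda$, and together they contribute at least $-C\osc_\Lambda f$. By Lemma~\ref{lem:window},
\[
\nabla\cT f\ge-C_N\nabla f+c\,\osc_\Lambda f .
\]
For large $\nu$, the operator $1+C_N^{-1}(\mathcal G+\nu\cT)$ therefore preserves increasing functions, after enlarging $C_N$. So does its exponential. The integrability condition in $\cI$ is preserved because $m$ is invariant and the rates are bounded.
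\end{proof}

\begin{proposition}[Domination]\label{prop:dom}
Let $\cB$ be an invariant local operator of range $R$ whose flux vanishes identically. For all $f\in\cI$ and $u\in\cD$,
\[
|\langle f,\cB u\rangle|\le C\langle f,\cT u\rangle\qquad\text{and}\qquad\langle f,\cS u\rangle\ge0 .
\]
\end{proposition}

\begin{proof}
The second claim follows from $\langle f,\cS u\rangle=-\sum_z\langle e_zf,e_zu\rangle$. In the same way, since $u$ does not depend on the marks,
\[
\big\langle f,(e^{\cS_\Lambda}\Pi_\Lambda-1)u\big\rangle
=-\int_0^1\sum_{z,z+1\in\Lambda}\big\langle e_z\Pi_\Lambda f,\;e_ze^{t\cS_\Lambda}u\big\rangle\,dt .
\]
Apply Lemma~\ref{lem:window}(3) to $1-u$. Then sum the increments of $\Pi_\Lambda f$ along a chain from the lowest to the highest height function, and use Lemma~\ref{lem:window}(2). Since $\osc_\Lambda u=0$ on degenerate classes, we obtain
\begin{equation}\label{eq:Tlower}
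\langle f,\cT u\rangle\ge c\sum_\Lambda\langle\osc_\Lambda f,\osc_\Lambda u\rangle .
\end{equation}

Now write $\cB_0^*1=g-\tau_kg$. By \eqref{eq:flux}, the mean of $g$ does not depend on the density, and we may take it to be zero. Then $Eg=0$, where $E$ averages over all rearrangements of the particles and all marks on the sites $1,\dots,R-k$. The operator $\mathcal N_0=g\,(1-E)$ satisfies $\mathcal N_01=0$ and $\mathcal N_0^*1=g$. Let $\mathcal N_x$ be its translates, and put
\[
\tilde\cB_x=\cB_x-\mathcal N_x+\mathcal N_{x+k}.
\]
Then $\cB=\sum_x\tilde\cB_x$ and $\tilde\cB_x1=\tilde\cB_x^*1=0$. Each $\tilde\cB_x$ acts inside a window $\Lambda$. On each class we may therefore subtract constants from both $f$ and $u$, which gives $|\langle f,\tilde\cB_xu\rangle|\le C\langle\osc_\Lambda f,\osc_\Lambda u\rangle$. We conclude by \eqref{eq:Tlower}.
\end{proof}

\subsection{Comparison with a more viscous process}
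Let $\nu_0$ be large enough for Proposition~\ref{prop:attr} to apply to $\cL$, $\bar\cL$ and their adjoints. Take it also larger than the constants of Proposition~\ref{prop:dom} for $\cL-\cH$ and $\cL-\bar\cL$. Until Section~\ref{sec:cont} we fix $\nu\ge\nu_0$, and we put
\[
\cM=\cL+\nu\cT,\qquad \cM^\eps=\bar\cL+2\nu\cT+\eps N^{1/2}\cS\quad(0<\eps\le1).
\]
Both have flux $j$. The semigroups of $\cM$ and $\cM^*$ preserve $\cI$. By the Trotter formula, those of $\cM^\eps$ and its adjoint preserve $\cI_0$. By Proposition~\ref{prop:dom},
\begin{equation}\label{eq:signs}
\langle f,\cH u\rangle\le\langle f,\cM u\rangle\le\langle f,\cM^\eps u\rangle\qquad(f\in\cI,\ u\in\cD).
\end{equation}
Hence $s\mapsto\langle e^{s\cM^*}f,e^{(T-s)\cM^\eps}u\rangle$ is non-increasing, and
\begin{equation}\label{eq:visc}
\langle f,e^{T\cM}u\rangle\le\langle f,e^{T\cM^\eps}u\rangle .
\end{equation}
For $f\in\cI_0$, the same argument gives \eqref{eq:visc} with the pair $(\cM,\cM^\eps)$ replaced by $(\cM^\eps,\cM^1)$, or by $(\gamma\cK,\gamma\cK+N^{1/2}\cS)$.

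\section{Comparison with TASEP}\label{sec:tasep}

For a state $\omega$, put $\hat h(x)=N^{-1/2}h(Nx)$ and $X(\varphi)=\int\varphi\,\hat h$. Let $\cC\subset\cD$ be the set of functions
\[
g=\prod_{i=1}^nG_i\big(X(\varphi_i)\big).
\]
Here the $\varphi_i\in C_c^\infty(\R)$ are non-negative with integral one. The $G_i$ are smooth and non-increasing, equal to $1$ near $-\infty$ and to $0$ near $+\infty$. We also regard $g$ as a function on $C(\R)$.

Let $g^{p,b}$ be $g$ evaluated at $h(p+\cdot)-b$. With $T=N^{3/2}t$, define the recentred semigroups
\[
\sP_tg=e^{T\cM}g^{j'T,\,jT},\qquad
\sP^\eps_tg=e^{T\cM^\eps}g^{j'T,\,jT},\qquad
\sP^\cK_tg=e^{\gamma T\cK}g^{\gamma(1-2\rho)T,\,\gamma\chi T},
\]
where $j$ and $j'$ are evaluated at $\rho$. The same formulas define them on all bounded functions.

\begin{proposition}[Two-sided comparison]\label{prop:sandwich}
For $t>0$ and $g\in\cC$ there is $C$ such that, for all $f\in\cI$,
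\[
\langle f,\sP^\cK_tg\rangle-CN^{-1/12}\le\langle f,\sP_tg\rangle\le\langle f,\sP^\eps_tg\rangle .
\]
\end{proposition}

The second inequality is \eqref{eq:visc}. For the first we need a Boltzmann--Gibbs estimate in $L^1$. Write $\bar\xi_x=\xi_x-\rho$.

\begin{lemma}\label{lem:BG}
Let $w$ be a local function of $\xi$ such that $\mu_{\rho'}(w)=O(|\rho'-\rho|^3)$. Let $(a_x)$ be supported on an interval of $CN$ sites, with $|a_x|\le C$ and $|a_{x+1}-a_x|\le C/N$. Let $\psi$ be a function of $h$ such that
\[
\sup_\xi\int|\psi|\,N^{-1/2}dh(0)\le C,\qquad\sum_z\int|e_z\psi|\,dm\le CN^{-1/2}.
\]
Then $|\langle\psi,\sum_xa_x\tau_xw\rangle|\le CN^{-1/12}$.
\end{lemma}

\begin{proof}
Put $\ell=N^{2/3}$. We claim that
\begin{equation}\label{eq:flow}
\sum_xa_x\tau_xw=\sum_z(\xi_z-\xi_{z+1})\Psi_z+r,\qquad\|\Psi_z\|_2\le C\ell^{1/2},\quad\|r\|_2\le CN^{1/2}/\ell ,
\end{equation}
with norms taken under $\mu_\rho$. Here $\Psi_z$ is a polynomial of bounded degree that does not involve $\xi_z$ or $\xi_{z+1}$, and it is non-zero for only $O(N)$ values of $z$.

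Expand $w$ in the monomials $\prod_{y\in A}\bar\xi_y$. By assumption, the coefficients sum to zero in each of the degrees $0$, $1$ and $2$. Translating a monomial by a bounded distance adds $O(N^{-1/2})$ to $\|r\|_2$. This disposes of degree one. It reduces degree two to the functions $\bar\xi_0(\xi_z-\xi_{z+1})$ with $z\ge1$, which have the required form.

In a monomial of degree at least three, replace the rightmost factor $\bar\xi_y$ by its average over $\{y,\dots,y+\ell-1\}$. The difference is
\[
\sum_{i=0}^{\ell-2}\Big(1-\frac{i+1}\ell\Big)(\xi_{y+i}-\xi_{y+i+1}).
\]
Then replace the leftmost factor by its average over $\ell$ sites to the left. In both steps, $\Psi_z$ is a sum over at most $\ell$ values of $x$ of bounded terms. These terms are orthogonal, because the smallest index of each of their monomials determines $x$. What remains is a sum over $O(N)$ values of $x$ of terms of norm $O(1/\ell)$. They are orthogonal, because the second smallest index determines $x$. This proves \eqref{eq:flow}.

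The remainder contributes at most $C\|r\|_2\le CN^{-1/6}$. A change of variables gives
\[
\langle\psi,(\xi_z-\xi_{z+1})\Psi_z\rangle=-\langle e_z\psi,\Psi_z\rangle .
\]
The parts of these integrals where $|\Psi_z|\le N^{5/12}$ sum to at most $CN^{-1/12}$. The other parts sum to at most $C\sum_z\mu_\rho(|\Psi_z|\one_{\{|\Psi_z|>N^{5/12}\}})$. Moments of polynomials of bounded degree are equivalent (hypercontractivity), so $\|\Psi_z\|_{20}\le CN^{1/3}$. The last sum is therefore $O(N^{-1/4})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sandwich}]
The flux of $\cH-\gamma\cK$ is $q(\rho')=j(\rho')-\gamma\rho'(1-\rho')$, and $q''(\rho)=0$ by the choice of $\gamma$. For $0\le s\le T$, let $g_s=g^{p_s,b_s}$, where
\[
p_s=\gamma(1-2\rho)T+q'(\rho)s,\qquad b_s=\gamma\chi T+q(\rho)s .
\]
Put $f_s=e^{s\cM^*}f\in\cI$ and $u_s=e^{\gamma(T-s)\cK}g_s\in\cD$. The function $s\mapsto\langle f_s,u_s\rangle$ goes from $\langle f,\sP_t^\cK g\rangle$ to $\langle f,\sP_tg\rangle$. Since $\cH$ commutes with $\cK$,
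\begin{equation}\label{eq:key}
\frac d{ds}\langle f_s,u_s\rangle=\langle f_s,(\cM-\cH)u_s\rangle+\big\langle\phi_s,(\partial_s+\cH-\gamma\cK)g_s\big\rangle .
\end{equation}
Here $\phi_s\in\cI_0$ is obtained by averaging $f_s$ over all marks and applying $e^{\gamma(T-s)\cK^*}$. The first term is non-negative by \eqref{eq:signs}.

For the second term, write $g_s=G(X_1,\dots,X_n)$, where the $X_i$ are the averages in the frame $(p_s,b_s)$. A move changes each $X_i$ by $O(N^{-3/2})$, and only $O(N)$ moves change it at all. Moreover, $\partial_iG$ vanishes unless $X_i$ lies in a fixed bounded interval. Taylor's formula gives, up to an error $O(N^{-2})$ in $L^1(m)$,
\[
(\partial_s+\cH-\gamma\cK)g_s=N^{-3/2}\sum_i\partial_iG\sum_xa^i_x\,\tau_xw ,
\]
where
\[
a^i_x=\varphi_i\Big(\frac{x-p_s}N\Big)+O(N^{-1}),\qquad w=(\cH-\gamma\cK)h(0)-q(\rho)-q'(\rho)\bar\xi_0 .
\]
The coefficients $a^i_x$ are the weights of $h(x)$ in $N^{3/2}X_i$. They and $w$ satisfy the assumptions of Lemma~\ref{lem:BG}. So does $\psi=\phi_s\,\partial_iG$. Indeed,
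\[
|e_z\psi|\le C\,e_z\phi_s+CN^{-3/2}\one_{\{|X_i|\le C\}},
\]
the last term is present for only $O(N)$ sites $z$, and \eqref{eq:mass} controls the first. The second term of \eqref{eq:key} is thus $O(N^{-3/2-1/12})$, uniformly in $f$. Integrating over $[0,T]$ proves the claim.
\end{proof}

\section{The weakly asymmetric limit}\label{sec:weak}

The generator $N^{3/2}\cM^\eps$ is weakly asymmetric, and its limit follows from the method of \cite{GJ}. We write $X_t(\varphi)=\int\varphi\,\fh^N_t$.

\begin{proposition}\label{prop:weak}
Fix $\eps>0$. Let $\mathcal G$ be an invariant and translation invariant generator on occupation variables, with flux $j$. Run $\mathcal G+\eps N^{1/2}\cS$ from $\mu_\rho$. Then $X_t(\varphi)$ is bounded in $L^2$ for each $t$ and each $\varphi\in C_c^\infty(\R)$. The finite-dimensional distributions of $X$ converge to those of $\int\varphi\,\fk^\eps_t$, where $\fk^\eps$ solves \eqref{eq:KPZ} with $\lambda=j''(\rho)$.
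\end{proposition}

\begin{proof}
Let $w=\mathcal Gh(0)-j(\rho)-j'(\rho)\bar\xi_0$. Since $\cS h$ is the discrete Laplacian of $h$, Dynkin's formula gives
\begin{equation}\label{eq:dynkin}
X_t(\varphi)=X_0(\varphi)+\eps\int_0^tX_s(\varphi'')\,ds+\int_0^t\sum_xa_x(s)\,\tau_xw\,ds+M_t(\varphi)+o(1).
\end{equation}
The error is small in $L^2$, and $a_x(s)$ discretizes $\varphi$ in the moving frame. The martingale $M$ has jumps $O(N^{-3/2})$. Its predictable quadratic variation converges in $L^2$ to $2\eps\chi t\|\varphi\|_2^2$, by stationarity and the law of large numbers. The contribution of $\mathcal G$ to this variation is $O(N^{-1/2})$.

Take a block of $\ell$ sites containing the support of $w$. Let $w_\ell$ be the conditional expectation of $w$ given the number of particles in the block. Let $Q_\ell=(\bar\xi^{\,\ell})^2-\chi/\ell$, where $\bar\xi^{\,\ell}$ is the block average of $\bar\xi$. The equivalence of ensembles \cite{GJ} gives
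\[
\Var(w_\ell)\le C\ell^{-2},\qquad\Var\big(w_\ell-\tfrac12j''(\rho)Q_\ell\big)\le C\ell^{-3}.
\]
In macroscopic time, the Dirichlet form is at least $\eps N^2$ times that of $\cS$, whose spectral gap on a block is at least $c\ell^{-2}$. By the Kipnis--Varadhan inequality, replacing $w_\ell$ by $w_{2\ell}$ in the integral over $[s,t]$ therefore costs at most $C(t-s)\ell\|\varphi\|_2^2/(\eps N)$ in squared $L^2$ norm. Summing over dyadic scales, and bounding the last remainder by stationarity, gives
\begin{equation}\label{eq:BG2}
\E\Big[\Big(\int_s^t\sum_xa_x\tau_x\big(w-\tfrac12j''(\rho)Q_\ell\big)\,dr\Big)^2\Big]
\le C\Big(\frac{(t-s)\ell}{\eps N}+\frac{(t-s)^2N}{\ell^2}\Big)\|\varphi\|_2^2 .
\end{equation}
We also have $\Var(\sum_xa_x\tau_xQ_\ell)\le CN\|\varphi\|_2^2/\ell$. Take $\ell=N\sqrt{t-s}$. The increment over $[s,t]$ of the term containing $w$ in \eqref{eq:dynkin} then has second moment at most $C_\eps(t-s)^{3/2}\|\varphi\|_2^2$. When this $\ell$ is smaller than the support of $w$, the same bound follows directly from stationarity. In particular,
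\begin{equation}\label{eq:var}
\limsup_N\E\big[(X_t(\varphi)-X_0(\varphi))^2\big]\le C_{\eps,t}\big(\|\varphi\|_2^2+\|\varphi'\|_2^2\big).
\end{equation}

These bounds make the density field $\mathcal Y^N_t(\varphi)=-X_t(\varphi')$ tight, with continuous limits whose marginals are white noises. Taking $\ell=\delta N$ in \eqref{eq:BG2} gives the estimate on $\mathcal A^\delta$ in (K3). It also identifies the limit of \eqref{eq:dynkin} as the martingale equation there. The reversed process has generator $\mathcal G^*+\eps N^{1/2}\cS$, which has the same form and has flux $-j$. By (K3), $\mathcal Y^N$ converges to $\partial_x\fk^\eps$.

It remains to recover the height from its gradient. Let $\int\varphi=1$ and $\varphi_L=L^{-1}\varphi(\cdot/L)$. Then $X_t(\varphi-\varphi_L)$ is a function of $\mathcal Y^N_t$. By \eqref{eq:var}, $X_t(\varphi_L)-X_0(\varphi_L)$ tends to zero in $L^2$ as $N\to\infty$ and then $L\to\infty$. The corresponding average of $\fk^\eps_t-\fk^\eps_0$ also tends to zero, because this field is centred, stationary and ergodic in space. This proves the convergence.
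\end{proof}

\begin{corollary}\label{cor:moment}
For the stationary processes generated by $\cM$, $\cM^\eps$ and $\gamma\cK$, the variables $X_t(\varphi)$ and $\fh^N_t(0)$ are bounded in $L^2$, uniformly in $N$ and in $\eps\le1$.
\end{corollary}

\begin{proof}
Let $\varphi\ge0$ have integral one, and put $Z=X_0(\varphi)-X_t(\varphi)$, which is centred. Take $f=\one_{\{X(\varphi)>y\}}\in\cI_0$ and $u=\one_{\{X(\varphi)\le0\}}\in\cD$. Integrating over the initial height gives $\langle f,\sP_tu\rangle=\E(Z-y)_+$, and similarly for the other processes.

By \eqref{eq:visc} and the sentence following it, $Z$ is thus dominated in the convex order by its analogue for $\cM^1$ or for $\gamma\cK+N^{1/2}\cS$. These analogues are bounded in $L^2$ by Proposition~\ref{prop:weak}. At a fixed time the spatial increments of $\fh^N_t$ are those of a rescaled random walk, which gives the remaining bounds.
\end{proof}

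\section{Identification of the limit}\label{sec:ident}

Let $P_t$ be the semigroup of the fixed point with parameters $(\chi,j''(\rho))$. By the theorems of Donsker and Skorokhod, we can realize configurations $\eta^N\sim\mu_\rho$ and a Brownian motion $\mathfrak b$ with variance $\chi$ on one probability space, with the following property. Almost surely, the rescaled heights, normalized to vanish at $0$, converge to $\mathfrak b$ in $C(\R)$ and are bounded by a random multiple of $1+|x|$.

Let $\omega^N_a$ be the state with configuration $\eta^N$ and $\hat h(0)=a$. Its image measure under $da\otimes\mathbb P$ is $m$. We write $u_N\to u$ if the $u_N$ are uniformly bounded and $u_N(\omega^N_a)\to u(\mathfrak b+a)$ in $da\otimes\mathbb P$-measure on $\{|a|\le A\}$, for every $A$. By (K1) and the tightness of spatial increments,
\begin{equation}\label{eq:quenched}
\sP^\cK_tg\to P_tg\qquad(g\in\cC).
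\end{equation}

Let $\mathcal V$ be the linear span of $\cC$ and the constants. It is an algebra that generates the Borel $\sigma$-field of $C(\R)$. Any bounded measurable function can therefore be approximated on $\{|a|\le A\}$, in measure, by uniformly bounded elements of $\mathcal V$.

\begin{proposition}\label{prop:strong}
If $u_N\to u$, then $\sP_tu_N\to P_tu$.
\end{proposition}

\begin{proof}
Fix $g\in\cC$ and put $d_N=\sP_tg-\sP_t^\cK g$.

\emph{Step 1: weak convergence.} Let $f=1-g'$ with $g'\in\cC$. For each of our processes, the pairing of $f$ with the recentred semigroup applied to $g$ is the stationary expectation of
\[
\Xi=\int_\R f(\fh^N_0+a)\,g(\fh^N_t+a)\,da .
\]
This is a continuous function of finitely many averages, with at most linear growth. By Corollary~\ref{cor:moment} it is uniformly integrable. Let $\Phi$ be the same expectation for the fixed point. Then (K1) gives $\langle f,\sP^\cK_tg\rangle\to\Phi$. It also shows that the stationary fixed point is centred.

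By Proposition~\ref{prop:weak}, $\langle f,\sP^\eps_tg\rangle$ converges to the same expectation $\Phi^\eps$ for $\fk^\eps$. By Corollary~\ref{cor:moment} and Fatou's lemma, the averages of $\fk^\eps_t$ are bounded in $L^2$ uniformly in $\eps$. They are centred, so the constants $c_\eps$ in (K2) tend to zero. Hence $\Phi^\eps\to\Phi$ as $\eps\to0$. Proposition~\ref{prop:sandwich} now gives
\begin{equation}\label{eq:weakconv}
\langle f,d_N\rangle\longrightarrow0 .
\end{equation}

\emph{Step 2: strong convergence.} By Corollary~\ref{cor:moment} and Chebyshev's inequality, for large $A$,
\[
\int_{\{|\hat h(0)|>A\}}|d_N|\,dm\le C/A .
\]
With this tail bound, \eqref{eq:weakconv} extends first to $f=1$, and then to all $f\in\mathcal V$. By \eqref{eq:quenched} and approximation, it also holds for the sequence $f=1-\sP^\cK_tg$.

On the other hand, $1-\sP_tg$ belongs to $\cI$. The first inequality of Proposition~\ref{prop:sandwich} is uniform in $f$, so $\langle1-\sP_tg,d_N\rangle\ge-CN^{-1/12}$. Therefore
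\[
\int d_N^2\,dm=\langle1-\sP_t^\cK g,d_N\rangle-\langle1-\sP_tg,d_N\rangle\le o(1).
\]
Together with \eqref{eq:quenched}, this proves the proposition when $u_N=u\in\mathcal V$.

\emph{Step 3: general functions.} Let $\phi\in\mathcal V$ and $A'>A$. By the invariance of $m$ and Corollary~\ref{cor:moment},
\[
\int_{\{|\hat h(0)|\le A\}}\sP_t|u_N-\phi|\,dm\le\int_{\{|\hat h(0)|\le A'\}}|u_N-\phi|\,dm+\frac{CA\,\|u_N-\phi\|_\infty}{(A'-A)^2}.
\]
The same bound holds for $P_t$, since Brownian motion is invariant for it modulo vertical shifts. Choose $A'$ large, and then choose $\phi$ close to $u$.
\end{proof}

Fix $0\le t_1\le\dots\le t_n$, points $x_l$ and real numbers $\theta_l$. For the process generated by $\cL+z\cT$ with $z\ge0$, define
\[
\Phi_N(z)=\E\Big[\exp\Big(i\sum_l\theta_l\,\fh^N_{t_l}(x_l)\Big)\,\Big|\,\eta(0)=\eta^N\Big].
\]
Let $\Phi_\infty$ be the analogous conditional expectation for the fixed point started from $\mathfrak b$.

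Multiplication by a bounded continuous function preserves the convergence $u_N\to u$. We may therefore iterate Proposition~\ref{prop:strong}, using the Markov property. Shifting the initial height by $a$ only multiplies these expectations by $\exp(ia\sum_l\theta_l)$, so we can set $a=0$. We obtain
\begin{equation}\label{eq:largez}
\Phi_N(\nu)\longrightarrow\Phi_\infty\quad\text{in }L^2(\mathbb P),\qquad\text{for every real }\nu\ge\nu_0 .
\end{equation}

\section{Analytic continuation: proof of Theorem~\ref{thm:main}}\label{sec:cont}

For $\theta\in\R$, let $V_\theta$ be the finite-dimensional space of functions $e^{i\theta h(0)}\phi(\eta)$, with the inner product of $L^2(\mu_\rho)$. Local operators preserve $V_\theta$. For $u\in V_\theta$, the function $|u|^2$ depends only on $\eta$. Hence, for an invariant generator $\mathcal G$ with rates $c(\omega,\omega')$,
\[
-\operatorname{Re}\,(u,\mathcal Gu)=\frac12\,\mu_\rho\Big(\sum_{\omega'}c(\omega,\omega')\,|u(\omega')-u(\omega)|^2\Big)=:\mathfrak D_{\mathcal G}(u).
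\]
By (A2), each move of $\cT$ can be decomposed into forward or backward moves of $\cL$. By compactness of the configuration space, their number and their distance from the window can be bounded uniformly. Both routes lead to the same height function, because they leave distant heights unchanged. The Cauchy--Schwarz inequality along these paths gives
\[
\mathfrak D_\cT\le C_*\,\mathfrak D_\cL ,
\]
with $C_*$ independent of $N$ and $\theta$.

Since $\cT$ is self-adjoint, for complex $z$ with $\operatorname{Re}z>-1/C_*$ we have
\[
\operatorname{Re}\,(u,(\cL+z\cT)u)=-\mathfrak D_\cL(u)-(\operatorname{Re}z)\,\mathfrak D_\cT(u)\le0 .
\]
So $e^{s(\cL+z\cT)}$ is a contraction of every $V_\theta$ for $s\ge0$. Multiplication by $e^{i\theta'h(x)}$ is an isometry from $V_\theta$ to $V_{\theta+\theta'}$. The function $\Phi_N(z)$ is obtained by applying finitely many of these operators to the constant $1$, up to a deterministic phase. The frame and the phase do not depend on $z$, because $\cT$ has zero flux.

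Thus $\Phi_N$ extends to an analytic function on the half-plane $\{\operatorname{Re}z>-1/C_*\}$, with values in the unit ball of $L^2(\mathbb P)$. By \eqref{eq:largez}, it converges to the constant $\Phi_\infty$ on $[\nu_0,\infty)$. By Vitali's theorem it converges to $\Phi_\infty$ on the whole half-plane. In particular,
\begin{equation}\label{eq:final}
\Phi_N(0)\longrightarrow\Phi_\infty\quad\text{in }L^2(\mathbb P).
\end{equation}
This is the convergence of the finite-dimensional distributions for $\cL$, conditionally on the initial configuration.

Finally, let $\mu^N$ be as in the theorem. Its densities with respect to $\mu_\rho$ are uniformly integrable, and so are those of its marginals on the ring. The law of $\fk_0$ is absolutely continuous with respect to that of $\mathfrak b$. Approximate $\Phi_\infty$ in $L^2(\mathbb P)$ by uniformly bounded continuous functions of $\mathfrak b$. By \eqref{eq:final} and uniform integrability, the $\mu^N$-expectation of $\Phi_N(0)$ converges to the expectation of $\Phi_\infty$ under the law of $\fk_0$. The finite-dimensional distributions therefore converge.

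Under $\mu_\rho$, the spatial increments of $\fh^N_t$ are those of a rescaled random walk, so they are tight in $C(\R)$. Uniform integrability transfers this tightness to $\mu^N$. This completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
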